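# A C\*-algebra with a faithful factor representation that is not primitive

Claude

*Autonomous unpublished manuscript*

> *We show in ZFC that every factor with separable predual which is not of type I contains a weakly dense C\*-algebra that is not primitive. Thus the kernel of a factor representation need not be a primitive ideal. The separability hypothesis cannot be removed.*

A C\*-algebra is *primitive* if one of its irreducible representations is faithful, and *prime* if no two of its nonzero ideals have zero intersection. A third condition lies between these. Call a C\*-algebra *factorial* if it has a faithful representation which generates a factor. Primitive algebras are factorial, and factorial algebras are prime.

By a theorem of Dixmier [9] the three conditions coincide for separable algebras; see also [5, Section 8.A]. Weaver [15] constructed a prime C\*-algebra that is not primitive. Further examples were found by Crabb [8], by Katsura [10], whose algebra is AF and can have density character $\aleph_1$, and by Abrams and Tomforde [1] among graph algebras. The algebras of [1], [10] and [15] fail to be primitive because they have no faithful cyclic representation. For the same reason they are not factorial and cannot act faithfully on a separable Hilbert space. (Tanaka's recent counterexample to Naimark's problem [14] does act on a separable Hilbert space, but it is simple, hence primitive.) As far as we know, it has remained open whether every factorial C\*-algebra is primitive.

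We show that this fails inside every non-type I factor with separable predual. In fact, every factor $M$ with separable predual has a weakly dense C\*-subalgebra all of whose faithful factor representations generate $M$ (Theorem 1). The hyperfinite II$_1$ factor yields a non-primitive example that is unital and nuclear and has a faithful trace. The same method gives a unital nuclear C\*-algebra on a separable Hilbert space that is prime but not factorial (Theorem 2). These results are proved in ZFC.

Theorem 1 cannot be improved in either of two natural ways. Under Martin's axiom every factorial C\*-algebra of density character less than $2^{\aleph_0}$ is primitive (Theorem 3). And in the group factor of a free group on more than $2^{\aleph_0}$ generators, every weakly dense C\*-subalgebra is primitive (Theorem 4).

As in [15], the aim is to make each pure state vanish on a nonzero ideal, but now the normal states of $M$ must be spared. We start with a separable weakly dense subalgebra $B$ of $M$. A state of $B$ which is singular relative to $M$ can be detected by a central sequence in $B$ that tends rapidly to zero in the strong topology of $M$. We adjoin to $B$ the resolvents of the tail sums of such sequences. The difficulty is that continuum many sequences are used, and the resolvents coming from any two of them must asymptotically commute. We achieve this by first replacing each sequence with a sequence of long averages. This device is suggested by the commutativity of macroscopic observables in statistical mechanics (cf. [12]).

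## 1. The construction

Ideals are closed and two-sided, representations are nonzero and nondegenerate, and $\mathbf N=\{1,2,\dots\}$. In a von Neumann algebra, "weakly" refers to the $\sigma$-weak topology. If $\pi$ is a representation of a C\*-algebra $A$ and $I$ is an ideal, then the weak closure of $\pi(I)$ is $e\pi(A)''$ for a central projection $e$. So a faithful factor representation is nondegenerate on every nonzero ideal.

Let $M$ be a von Neumann algebra with separable predual, not necessarily a factor, acting on a separable Hilbert space. Fix a faithful normal state $\omega$ on $M$ and a separable weakly dense C\*-subalgebra $B$ containing $1$. A representation of a weakly dense C\*-subalgebra of $M$ is called *normal* if it extends to a normal representation of $M$.

The canonical surjection $B^{**}\to M$ has kernel $(1-z)B^{**}$ for a central projection $z$. Call a state $\rho$ of $B$ *singular* if $\rho(z)=0$. A representation of $B$ is normal exactly when its extension to $B^{**}$ sends $z$ to $1$, that is, when none of its vector states is singular.

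Fix a norm dense sequence $(d_j)$ in the set of positive contractions of $B$, with each term repeated infinitely often. A *test* is a sequence $p_0<p_1<\cdots$ in $\mathbf N$ such that the elements $c_k=d_{p_k}$ satisfy

$$\sum_{j\le p_{k-1}}\|[c_k,d_j]\|<2^{-k}\qquad\text{and}\qquad\omega(c_k)<2^{-k}\tag{1}$$

for all $k\ge1$. Note that $p_{k-1}\ge k$ and that $\sum_{j<k}\|[c_j,c_k]\|<2^{-k}$. Put $q_k=c_k^2$ and $J_k=\{p_{k-1}+1,\dots,p_k\}$.

Independently of any test, divide $\mathbf N$ into consecutive intervals $K_1,K_2,\dots$ with $|K_l|=4^l$, and let $\delta_k=4^{-l}$ for $k\in K_l$. Every element of $K_l$ is at least $l$. Given a test, define the following elements of $B$:

$$m_l=4^{-l}\sum_{k\in K_l}q_k,\qquad h_{n,N}=\sum_{l=n}^Nm_l,\qquad r_{n,N}=(1+h_{n,N})^{-1}.$$

Empty sums are zero. As $N\to\infty$ the operators $r_{n,N}$ decrease strongly to an element $r_n\in M$, and $0\le r_1\le r_2\le\cdots\le1$. For $N\ge n$ we have

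$$m_n/2\le1-(1+m_n)^{-1}\le1-r_{n,N}\le h_{n,N}.$$

In particular $\omega(1-r_n)\le\sum_{k\ge n}2^{-k}$. Therefore

$$m_n\le2(1-r_n),\qquad\text{and}\qquad r_n\to1\text{ strongly.}\tag{2}$$

Say that a set $\mathcal T$ of tests is *sufficient* if for every singular state $\rho$ some test in $\mathcal T$ satisfies $\rho(m_l)\not\to0$. Lemma 1 below shows that the set of all tests is sufficient. Fix a sufficient set $\mathcal T$, and let $A\subset M$ be the C\*-algebra generated by $B$ and the operators $r_n$, for all $n\in\mathbf N$ and all tests in $\mathcal T$.

A second set of generators will be convenient. Let $f$ be the homeomorphism of $[0,1]$ given by $f(t)=e^{1-1/t}$ and $f(0)=0$, and put

$$x_{n,N}=f(r_{n,N})=e^{-h_{n,N}},\qquad x_n=f(r_n).$$

Then $A$ is also generated by $B$ and the operators $x_n$. Continuous functional calculus is strongly continuous on bounded sets of self-adjoint operators, so $x_{n,N}\to x_n$ strongly.

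## 2. Proof of the main result

Throughout this section $M$, $B$ and $A$ are as in Section 1. When two tests are considered, the objects belonging to the second carry a prime. The letter $C$ denotes an absolute constant, which may change from line to line.

The first lemma uses the convexity argument that produces quasicentral approximate units [2], [4].

**Lemma 1.** *Let $\rho$ be a singular state of $B$, let $F\subset B$ be finite, and let $\epsilon>0$. There is a positive contraction $c\in B$ such that $\omega(c)<\epsilon$, $\rho(c)>1-\epsilon$, and $\|[c,b]\|<\epsilon$ for all $b\in F$. Consequently the set of all tests is sufficient.*

*Proof.* By Kaplansky's density theorem, some net of positive contractions $c\in B$ converges weak\* to the central projection $1-z\in B^{**}$. Along this net the tuple

$$\big(\omega(c),\ 1-\rho(c),\ ([c,b])_{b\in F}\big)$$

tends to zero in the weak topology of the Banach space $\mathbf C^2\oplus B^F$. As $c$ ranges over all positive contractions these tuples form a convex set, so zero lies in its norm closure. This proves the first assertion.

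Since every tail of $(d_j)$ is dense, we can now choose $p_0<p_1<\cdots$ recursively so that (1) holds and $\rho(c_k)>1/2$. Then $\rho(q_k)\ge\rho(c_k)^2>1/4$ for all $k$, and so $\rho(m_l)>1/4$ for all $l$. ∎

The next lemma is the main estimate. It assumes no relation between the two tests.

**Lemma 2.** *For any two tests, any $l\le n$, and any $N$, we have $\|[r_{n,N},m_l']\|\le5\cdot2^{-l}$.*

*Proof.* Positive contractions $a$ and $b$ satisfy

$$\|[a^2,b^2]\|\le4\|[a,b]\|,\qquad a^2b^2+b^2a^2=2ab^2a+[a,[a,b^2]]\ge-4\|[a,b]\|.\tag{3}$$

Let $S=K_n\cup\cdots\cup K_N$, and write $h=h_{n,N}=\sum_{j\in S}\delta_jq_j$ and $r=r_{n,N}$. Then

$$[r,m_l']=-r[h,m_l']r=-\sum_{j\in S,\ k\in K_l}4^{-l}\delta_j\,r[q_j,q_k']r.$$

In this sum $j,k\ge l$ and $\delta_j\le4^{-l}$. We sort the pairs $(j,k)$ into three classes.

First take the pairs for which $J_j$ and $J_k'$ are disjoint. If $J_j$ lies to the left of $J_k'$ then $p_j\le p'_{k-1}$. So by (1), the sum of $\|[c_j,c_k']\|$ over these pairs is at most $\sum_{k\ge l}2^{-k}=2\cdot2^{-l}$. The same bound holds for the pairs in the opposite order. By (3), and since $4^{-l}\delta_j\le1/16$, this class contributes at most $2^{-l}$ in norm.

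Next take the pairs for which $J_j$ meets $J_k'$ without being contained in it. Then $J_j$ contains the least or the greatest element of $J_k'$, so there are at most two such $j$ for each $k$. This class contributes at most $(2\cdot4^l)(2\cdot4^{-2l})\le2\cdot2^{-l}$.

The remaining pairs are those for which $j$ belongs to $S_k=\{j\in S:J_j\subset J_k'\}$. The sets $S_k$ are disjoint. Put $g_k=\sum_{j\in S_k}\delta_jq_j$. Then $h^2-\sum_{k\in K_l}g_k^2$ is the sum of $\delta_i\delta_jq_iq_j$ over those $(i,j)\in S\times S$ which lie in no $S_k\times S_k$. This set of pairs is symmetric and its diagonal terms are positive, so (3) and (1) give

$$h^2-\sum_{k\in K_l}g_k^2\ \ge\ -\frac4{16}\sum_j\sum_{i<j}\|[c_i,c_j]\|\ \ge\ -1.$$

Hence $\sum_kg_k^2\le(1+h)^2$, which says that $\sum_k\|g_kr\xi\|^2\le\|\xi\|^2$ for every vector $\xi$. By the Cauchy–Schwarz inequality, $T=\sum_{k\in K_l}q_k'g_kr$ has norm at most $|K_l|^{1/2}=2^l$. So the third class contributes

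$$4^{-l}\Big\|\sum_{k\in K_l}r[g_k,q_k']r\Big\|=4^{-l}\|T^*r-rT\|\le2\cdot2^{-l}.$$

Adding the three bounds proves the lemma. ∎

**Lemma 3.** *For any test and any $l\ge n$, we have $\|x_n-x_{n,l}x_{l+1}\|\le2^{-l}$. For any two tests, $\|[x_n,x_n']\|\le C2^{-n}$.*

*Proof.* For positive operators $a,b$ and any operator $T$,

$$\|[e^{-a},T]\|\le\|[a,T]\|,\qquad\|e^{-a-b}-e^{-a}e^{-b}\|\le\|[a,b]\|.\tag{4}$$

The first inequality follows by differentiating $e^{-ta}Te^{-(1-t)a}$ on $[0,1]$. The second follows from the first, because the derivative of $e^{-ta}e^{-tb}e^{-(1-t)(a+b)}$ is $e^{-ta}[e^{-tb},a]e^{-(1-t)(a+b)}$.

Also, $f$ extends to a smooth compactly supported function on $\mathbf R$, so $f(t)=\int g(s)e^{ist}\,ds$ with $\int|s\,g(s)|\,ds<\infty$. For a positive contraction $r$ we have $\|[e^{isr},T]\|\le|s|\,\|[r,T]\|$, and therefore

$$\|[f(r),T]\|\le C\|[r,T]\|.\tag{5}$$

Let $n\le l\le N$. By (1) and (3), $\|[h_{n,l},h_{l+1,N}]\|\le\frac4{16}\sum_{k>l}2^{-k}\le2^{-l}$. So (4) gives

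$$\|x_{n,N}-x_{n,l}x_{l+1,N}\|\le2^{-l}.\tag{6}$$

The first assertion follows by taking the strong limit as $N\to\infty$.

For the second, fix $N$ and put $\gamma_n=\|[x_{n,N},x'_{n,N}]\|$, so that $\gamma_{N+1}=0$. Let $n\le N$, and write $a=x_{n,n}=e^{-m_n}$ and $b=x_{n+1,N}$. By (6) with $l=n$ and the Leibniz rule,

$$\gamma_n\le4\cdot2^{-n}+\|[ab,a'b']\|\le4\cdot2^{-n}+\|[a,a']\|+\|[b,a']\|+\|[a,b']\|+\gamma_{n+1}.$$

By (4), (5) and Lemma 2,

$$\|[b,a']\|\le\|[b,m_n']\|\le C\|[r_{n+1,N},m_n']\|\le C2^{-n}.$$

The same argument bounds $\|[a,a']\|$ and, with the tests interchanged, $\|[a,b']\|$. Thus $\gamma_n\le\gamma_{n+1}+C2^{-n}$. Summing gives $\gamma_n\le C2^{-n}$ with a constant independent of $N$, and we let $N\to\infty$. ∎

Let $\pi$ be any representation of $A$. For each test in $\mathcal T$, the sequence $\pi(r_n)$ increases in $n$ and the sequence $\pi(r_{n,N})$ decreases in $N$. So the strong limits

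$$w=\lim_n\pi(r_n)\in\pi(A)'',\qquad y_n=\lim_N\pi(x_{n,N})\in\pi(B)''$$

exist, and $\pi(x_n)\to f(w)$ strongly.

**Lemma 4.** *For each test in $\mathcal T$ we have $\pi(x_n)=y_nf(w)$, and $w$ lies in the center of $\pi(A)''$. Hence $\pi(A)''$ is generated by $\pi(B)$ together with the center of $\pi(A)''$. If $B$ is nuclear then so is $A$.*

*Proof.* Apply $\pi$ to the first estimate in Lemma 3 and let $l\to\infty$. This gives $\pi(x_n)=y_nf(w)$.

If $n\ge j$, then (1) implies

$$\|[r_n,d_j]\|\le\sup_N\|[h_{n,N},d_j]\|\le2\sum_{k\ge n}2^{-k}.$$

Therefore $w$ commutes with $\pi(B)$, and hence with $\pi(B)''$. For any second test in $\mathcal T$, the second estimate in Lemma 3 shows that $f(w)$ commutes with $f(w')$. As $f$ is a homeomorphism, $w$ commutes with $f(w')$, and hence with $\pi(x_n')=y_n'f(w')$. So $w$ commutes with all the generators of $\pi(A)$. This proves the first two sentences of the lemma.

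Now recall that a C\*-algebra is nuclear if and only if its bidual is injective (see [7]). Suppose $B$ is nuclear, and let $Z$ be the center of $A^{**}$. Taking $\pi$ to be the universal representation, we see that multiplication maps the nuclear algebra $B\otimes Z$ onto a weakly dense subalgebra of $A^{**}$. Thus $A^{**}$ is a direct summand of $(B\otimes Z)^{**}$, and it is injective. ∎

The next lemma says that the ideals of $A$ determine which of its representations are normal.

**Lemma 5.** *A representation $\pi$ of $A$ is normal if and only if it is nondegenerate on every ideal of $A$ that is weakly dense in $M$.*

*Proof.* Necessity is clear. Assume the condition holds, and fix a test in $\mathcal T$ and $0<t<1$. Let $e$ be the spectral projection of $w$ for $[0,t]$. It is central by Lemma 4, so

$$I=\{a\in A:e\pi(a)=0\}$$

is an ideal. Since $e\pi(r_n)\le ew\le te$, this ideal contains $(r_n-t)_+$ for every $n$. By (2) these operators converge strongly to $(1-t)1$, so $I$ is weakly dense. Hence $e=0$. Since $t$ was arbitrary, $w=1$.

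Now (2) shows that $\pi(m_n)\to0$ strongly, for every test in $\mathcal T$. Because $\mathcal T$ is sufficient, no vector state of $\pi|_B$ is singular. Thus $\pi|_B$ extends to a normal representation $\tilde\pi$ of $M$. By Lemma 4,

$$\pi(x_n)=y_nf(1)=\lim_N\tilde\pi(x_{n,N})=\tilde\pi(x_n).$$

So $\pi$ and $\tilde\pi$ agree on the generators of $A$. ∎

**Theorem 1.** *Let $M$ be a factor with separable predual. Every separable, unital, weakly dense C\*-subalgebra $B$ of $M$ is contained in a C\*-algebra $A\subset M$, nuclear if $B$ is, such that every faithful factor representation $\pi$ of $A$ extends to an isomorphism of $M$ onto $\pi(A)''$.*

*If $M$ is not of type I, then $A$ has a faithful factor representation on a separable Hilbert space, and in particular is prime, but $A$ is not primitive. Thus a factor with separable predual has a weakly dense non-primitive C\*-subalgebra if and only if it is not of type I.*

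*Proof.* Construct $A$ from the set of all tests, which is sufficient by Lemma 1. The statement about nuclearity is in Lemma 4. A faithful factor representation $\pi$ of $A$ is nondegenerate on every nonzero ideal, so it is normal by Lemma 5. Its normal extension maps $M$ onto $\pi(A)''$, and is injective because $M$ is a factor.

In particular, if $A$ has a faithful irreducible representation then $M$ is of type I. Conversely, a type I factor is the algebra of all bounded operators on some Hilbert space, and each of its weakly dense C\*-subalgebras acts irreducibly there. ∎

One consequence is that primitivity cannot be read off from the ideal lattice, even for nuclear algebras.

**Corollary.** *There is a unital nuclear C\*-algebra $A$ with a faithful tracial state such that $A$ is not primitive but $A\otimes M_{2^\infty}$ is primitive. These two algebras have isomorphic ideal lattices.*

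*Proof.* Apply Theorem 1 to the CAR algebra $B=M_{2^\infty}$ inside the hyperfinite II$_1$ factor $R$. An ideal of $A\otimes M_{2^\infty}$ is determined by its intersections with the algebras $A\otimes M_{2^n}$, so it equals $I\otimes M_{2^\infty}$ for a unique ideal $I$ of $A$.

Let $A$ act on $L^2(R)$ on the left, and let $B^{\rm op}\cong M_{2^\infty}$ act on the right. The resulting representation of $A\otimes M_{2^\infty}$ has commutant $R'\cap R=\mathbf C$. It is faithful on $A\otimes1$, and hence faithful. ∎

## 3. A prime algebra that is not factorial

We now apply the construction to a von Neumann algebra with diffuse center. Let $B=\bigotimes_{i\in\mathbf N}M_2$. Write $B_{s,s'}$ for the tensor product of the factors with $s<i\le s'$, and put $B_s=B_{0,s}$.

For $t\in[0,1]$, consider the product state of $B$ whose factors all have density matrix ${\rm diag}(t,1-t)$. Represent $B$ on the direct integral of the GNS spaces of these states with respect to Lebesgue measure. This is a separable Hilbert space. Let $M=B''$. By the law of large numbers, the averages $\frac1n\sum_{i\le n}e_{11}^{(i)}$ converge strongly to the scalar $t$ on the fiber over $t$. So the operator $Z$ of multiplication by $t$ is a central element of $M$, and it has no eigenvalues.

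Choose the sequence $(d_j)$ so that it includes a dense set of positive contractions of each $B_{s,s'}$. Call a test *local* if there are $0=s_0<s_1<\cdots$ with $c_k\in B_{s_{k-1},s_k}$ for all $k$.

The local tests are sufficient. Indeed, at step $k$ of the recursion in Lemma 1, include in $F$ a finite group of unitaries that spans $B_{s_{k-1}}$. Averaging the conjugates of $c$ by this group moves $c$ by less than $\epsilon$ and puts it in

$$B_{s_{k-1}}'\cap B=\overline{\textstyle\bigcup_sB_{s_{k-1},s}}.$$

It can then be approximated by some $d_{p_k}$ lying in some $B_{s_{k-1},s_k}$. In this section $A$ is the algebra constructed from the local tests.

**Lemma 6.** *Every nonzero ideal of $A$ is weakly dense in $M$.*

*Proof.* Suppose the ideal $I$ is not weakly dense. Then $eI=0$ for some nonzero central projection $e\in M$. Choose a normal state $\psi$ of $M$ with $\psi(e)=1$. Using the decomposition $M=B_s\otimes(B_s'\cap M)$, define

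$$\Phi_s={\rm id}\otimes\psi|_{B_s'\cap M}:M\to B_s.$$

This map is unital and completely positive. It fixes $B_s$, and it vanishes on $I$ because $\Phi_s(a)=\Phi_s(ea)$. Let $\Phi:M\to M$ be a cluster point of $(\Phi_s)$ in the topology of pointwise weak convergence. Then $\Phi$ is unital and completely positive, fixes $B$, and vanishes on $I$.

Fix a local test, $n\in\mathbf N$, and $\nu\in\{1,2\}$. The $q_k$ commute, so $x_n^\nu$ is the strongly convergent product of the operators $e^{-\nu\delta_kq_k}$ over $k\ge\min K_n$. For large $s$, take $k$ with $s_{k-1}\le s<s_k$ and write

$$x_n^\nu=a_k\,e^{-\nu\delta_kq_k}\,b_k.$$

Here $a_k\in B_s$ is the product of the earlier factors and $b_k\in B_s'\cap M$ is the product of the later ones. It follows that

$$\|\Phi_s(x_n^\nu)-\psi(b_k)a_k\|\le2\delta_k.$$

As $s\to\infty$ we have $\delta_k\to0$ and $a_k\to x_n^\nu$ strongly. The sequence $(b_k)$ is increasing and includes $x_l^\nu$ for all large $l$, so $b_k\to1$ strongly by (2). Hence $\Phi(x_n)=x_n$ and $\Phi(x_n^2)=x_n^2$.

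By Choi's multiplicative domain theorem [6], a unital completely positive map $\Phi$ is a homomorphism on the C\*-algebra generated by the self-adjoint elements $a$ with $\Phi(a^2)=\Phi(a)^2$. So $\Phi$ is the identity on $A$, and $I=0$. ∎

**Theorem 2.** *There is a unital nuclear C\*-algebra, acting on a separable Hilbert space, that is prime but has no faithful factor representation.*

*Proof.* The algebra $A$ is nuclear by Lemma 4. It is prime by Lemma 6, since two weakly dense ideals cannot have zero product. By Lemma 5, a faithful factor representation of $A$ would extend to a normal factor representation $\tilde\pi$ of $M$. Then $\tilde\pi(Z)$ would be a scalar $\lambda$, and by normality $\tilde\pi$ would send the spectral projection of $Z$ for $\{\lambda\}$ to $1$. But that projection is zero. ∎

## 4. The size of a counterexample

The algebras constructed above have density character at most $2^{\aleph_0}$, since they act on separable Hilbert spaces. In view of Katsura's example [10], one might hope to reduce this to $\aleph_1$. That cannot be done in ZFC.

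We use the following facts from Choquet theory [3, Section I.4]. Let $Q$ be a compact convex set. For a continuous real function $g$ on $Q$, let $\hat g$ be the infimum of the continuous affine functions that dominate $g$, and let $Q_g=\{g=\hat g\}$. Each $Q_g$ is a $G_\delta$ set, and $\bigcap_gQ_g$ is the set of extreme points of $Q$. Every point of $Q$ is the barycenter of a Radon probability measure that gives measure one to each $Q_g$. Since $\|\hat g_1-\hat g_2\|_\infty\le\|g_1-g_2\|_\infty$, the intersection is unchanged if $g$ is restricted to a dense set.

**Theorem 3.** *Assume Martin's axiom. Then every factorial C\*-algebra of density character less than $2^{\aleph_0}$ is primitive. Consequently, the existence of a factorial non-primitive C\*-algebra of density character $\aleph_1$ is independent of ZFC.*

*Proof.* Let $A$ have density character $\kappa<2^{\aleph_0}$, and let $\rho$ be a vector state of a faithful factor representation. The restriction of $\rho$ to every nonzero ideal has norm one. Let $Q$ be the set of positive functionals on $A$ of norm at most one, with the weak\* topology, and let $\mu$ be a measure as above with barycenter $\rho$. By the Stone–Weierstrass theorem $C(Q)$ has density character at most $\kappa$. So the set of extreme points of $Q$ is an intersection of $\kappa$ Borel sets of measure one.

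Let $D$ be a set of at most $\kappa$ positive norm one elements of $A$ that is dense among all such elements. For $a\in D$, let $I_a$ be the nonzero ideal generated by $(a-\frac12)_+$. Every nonzero ideal $I$ contains some $I_a$, because some $a\in D$ has norm less than $1/2$ in $A/I$.

The closed set $N_a=\{\phi\in Q:\phi|_{I_a}=0\}$ has measure zero, because $\rho(b)\le1-\mu(N_a)$ for every positive contraction $b\in I_a$.

Martin's axiom implies, by a standard argument, that any $\kappa$ Borel sets of measure one have a common point. Namely, the compact sets of positive measure, ordered by inclusion, satisfy the countable chain condition. By inner regularity, those contained in a given set of measure one form a dense subset. A filter meeting $\kappa$ such dense subsets has nonempty intersection by compactness.

We obtain an extreme point $\phi$ of $Q$ lying in no $N_a$. It is a pure state that vanishes on no nonzero ideal, so its GNS representation is irreducible and faithful.

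For the last assertion, no example of density character $\aleph_1$ exists if Martin's axiom holds and $2^{\aleph_0}>\aleph_1$. Under the continuum hypothesis Theorem 1 supplies one, since the algebra given there is nonseparable by Dixmier's theorem. ∎

## 5. Large factors

Finally we show that Theorem 1 does not extend to all factors. Let $X$ be a set of cardinality greater than $2^{\aleph_0}$, and let $F_X$ be the free group on $X$. In this section $M=L(F_X)$ acts on $l^2(F_X)$, with trace $\tau$ and generating unitaries $u_i$ ($i\in X$), and $A$ is an arbitrary weakly dense C\*-subalgebra of $M$.

For $S\subset X$, let $M_S=L(F_S)$, and let $E_S$ be the trace preserving conditional expectation onto $M_S$. Every element of $M$ lies in $M_S$ for some countable $S$.

The next proof ends with a version of Powers' averaging argument [13].

**Lemma 7.** *There is a countable set $S\subset X$ such that every nonzero ideal of $A$ contains a nonzero positive element of $M_S$.*

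*Proof.* For each $i\in X$ choose a contraction $a_i\in A$ with $\|a_i-u_i\|_2<1/4$, and a countable set $S_i\ni i$ with $a_i\in M_{S_i}$. Then $\|a_i-a_j\|_2>1/2$ for $i\ne j$. By the $\Delta$-system lemma [11, Theorem II.1.6], there are a set $Y\subset X$ of cardinality $(2^{\aleph_0})^+$ and a countable set $S$ such that $S_i\cap S_j=S$ for all distinct $i,j\in Y$.

Up to relabeling the elements of $S_i\setminus S$, there are only $2^{\aleph_0}$ possibilities for the pair $(S_i,a_i)$. So after shrinking $Y$ we may assume that for all $i,j\in Y$ some bijection $S_i\to S_j$ fixes $S$ pointwise and carries $a_i$ to $a_j$. In particular $E_S(a_i)=E_S(a_j)$.

Let $I$ be a nonzero ideal of $A$. It is weakly dense in the factor $M$, so it contains a positive contraction $x$ with $\|1-x\|_2<1/4$. Choose a countable $T\supset S$ with $x\in M_T$. All but countably many $i\in Y$ satisfy $S_i\cap T=S$. Among them choose distinct elements $i_1,j_1,i_2,j_2,\dots$, and put

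$$b_k=a_{i_k}-a_{j_k},\qquad D_k=(S_{i_k}\cup S_{j_k})\setminus S,\qquad y_k=b_k^*xb_k\in I\cap M_{T\cup D_k}.$$

The sets $D_k$ are disjoint from each other and from $T$. By the relabeling property, the positive element $y=E_T(y_k)$ does not depend on $k$. It is nonzero because $E_T$ is faithful and $\|xb_k\|_2\ge\|b_k\|_2-2\|1-x\|_2>0$.

We claim that $y\in M_S$. If $g,g'\in F_{S\cup D_k}\setminus F_S$ and $v\in F_T\setminus F_S$, then no letter from $D_k$ cancels in the product $g^{-1}vg'$, so this product is not in $F_T$. Since $E_S(b_k)=0$, it follows that $E_T\big(b_k^*(x-E_S(x))b_k\big)=0$. Hence

$$y=E_T\big(b_k^*E_S(x)b_k\big)\in E_T(M_{S\cup D_k})=M_S.$$

It remains to show that $y\in I$. Let $W_k$ be the set of reduced words that contain a letter outside $T^{\pm1}$, the first such letter being in $D_k^{\pm1}$. These sets are disjoint. Let $P_k$ be the projection onto $l^2(W_k)$.

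Left multiplication by any element of $F_{T\cup D_k}\setminus F_T$ maps the complement of $W_k$ into $W_k$. So $z_k=y_k-y$ satisfies $(1-P_k)z_k(1-P_k)=0$, that is,

$$z_k=P_kz_k+(1-P_k)z_kP_k.$$

The $P_k$ are orthogonal and $\|z_k\|\le4$, so $\|z_1+\cdots+z_n\|\le8\sqrt n$. Thus $(y_1+\cdots+y_n)/n\to y$ in norm, and $y\in I$. ∎

**Lemma 8.** *For every countable $S\subset X$ there is a pure state of $A$ that agrees with $\tau$ on $A\cap M_S$.*

*Proof.* Each $u_i$ is the strong limit of a bounded sequence in $A$. By repeatedly adjoining the generators that occur in these sequences, any countable subset of $X$ can be enlarged to a countable $T$ for which $A\cap M_T$ is weakly dense in $M_T$. Choose such sets with $S\subset T_1\subsetneq T_2\subsetneq\cdots$, and write $M_k=M_{T_k}$.

Put $v_1=1$. Given $v_k\in M_k$, choose $i\in T_{k+1}\setminus T_k$ and a nonzero spectral projection $e_k$ of $u_i$ whose trace $t_k$ satisfies $t_k^{1/2}\|v_k\|^2\le1/k$. Then put $v_{k+1}=t_k^{-1/2}v_ke_k$. Since $e_k$ is free from $M_k$, every $a\in M_k$ satisfies

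$$\|ae_k\|_2=t_k^{1/2}\|a\|_2,\qquad\|e_k(a-\tau(a))e_k\|_2=t_k\|a-\tau(a)\|_2.\tag{7}$$

By the first identity, $a\mapsto t_k^{-1/2}ae_k$ defines an isometry of left $M_k$-modules from $L^2(M_k)$ into $L^2(M_{k+1})$. Let $L$ be the inductive limit of these Hilbert spaces. The algebra $\bigcup_kM_k$ acts on $L$. Each $M_k$ acts normally, since it does so on $L^2(M_j)$ for all $j\ge k$.

Let $\xi_k\in L$ be the image of $1\in L^2(M_k)$. Then $\xi_k=t_k^{-1/2}e_k\xi_{k+1}$, so $e_k\xi_k=\xi_k$ and $\xi_1=v_k\xi_k$. The second identity in (7) gives

$$\|e_ka\xi_k-\tau(a)\xi_k\|\le t_k^{1/2}\|a\|\qquad(a\in M_k).\tag{8}$$

Let $A_0$ be the norm closure of $\bigcup_k(A\cap M_k)$, and let $L_0$ be the closure of $\bigcup_kM_k\xi_1$. We claim that $A_0$ acts irreducibly on $L_0$. Let $V$ be an operator on $L_0$ commuting with $A_0$, extended by zero to $L$. By normality $V$ commutes with every $M_k$. So for $a\in M_k$,

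$$\langle Va\xi_1,\xi_1\rangle=\langle Ve_kv_k^*av_k\xi_k,\xi_k\rangle.$$

By (8) and the choice of $t_k$, this number is within $\|V\|\|a\|/k$ of

$$\tau(v_k^*av_k)\langle V\xi_k,\xi_k\rangle=\langle a\xi_1,\xi_1\rangle\langle V\xi_k,\xi_k\rangle.$$

Let $\lambda$ be a cluster point of the numbers $\langle V\xi_k,\xi_k\rangle$. Then $\langle(V-\lambda)a\xi_1,\xi_1\rangle=0$ for all $a\in\bigcup_kM_k$. Replacing $a$ with $b^*a$ shows that $V=\lambda$ on $L_0$, which proves the claim.

Thus $\xi_1$ defines a pure state of $A_0$, and this state agrees with $\tau$ on $A\cap M_1$. Extend it to a pure state of $A$. ∎

**Theorem 4.** *If $X$ has cardinality greater than $2^{\aleph_0}$, then every weakly dense C\*-subalgebra of the II$_1$ factor $L(F_X)$ is primitive.*

*Proof.* Take $S$ as in Lemma 7, and let $\phi$ be a pure state as in Lemma 8. Since $\tau$ is faithful, $\phi$ vanishes on no nonzero ideal of $A$. So its GNS representation is faithful. ∎

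We do not know whether a weakly dense non-primitive subalgebra exists in every non-type I factor whose predual has density character at most $2^{\aleph_0}$.

## References

[1] G. Abrams and M. Tomforde, A class of C\*-algebras that are prime but not primitive, *Münster J. Math.* **7** (2014), 489–514; arXiv:1306.6669.

[2] C. A. Akemann and G. K. Pedersen, Ideal perturbations of elements in C\*-algebras, *Math. Scand.* **41** (1977), 117–139.

[3] E. M. Alfsen, *Compact Convex Sets and Boundary Integrals*, Springer (1971).

[4] W. Arveson, Notes on extensions of C\*-algebras, *Duke Math. J.* **44** (1977), 329–355.

[5] B. Bekka and P. de la Harpe, *Unitary Representations of Groups, Duals, and Characters*, Amer. Math. Soc. (2020); arXiv:1912.07262.

[6] M.-D. Choi, A Schwarz inequality for positive linear maps on C\*-algebras, *Illinois J. Math.* **18** (1974), 565–574.

[7] M.-D. Choi and E. G. Effros, Nuclear C\*-algebras and injectivity: the general case, *Indiana Univ. Math. J.* **26** (1977), 443–446.

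[8] M. J. Crabb, A new prime C\*-algebra that is not primitive, *J. Funct. Anal.* **236** (2006), 630–633.

[9] J. Dixmier, Sur les C\*-algèbres, *Bull. Soc. Math. France* **88** (1960), 95–112.

[10] T. Katsura, Non-separable AF-algebras, in *Operator Algebras: The Abel Symposium 2004*, Springer (2006), 165–173; arXiv:math/0504423.

[11] K. Kunen, *Set Theory: An Introduction to Independence Proofs*, North-Holland (1980).

[12] O. E. Lanford III and D. Ruelle, Observables at infinity and states with short range correlations in statistical mechanics, *Comm. Math. Phys.* **13** (1969), 194–215.

[13] R. T. Powers, Simplicity of the C\*-algebra associated with the free group on two generators, *Duke Math. J.* **42** (1975), 151–156.

[14] R. Tanaka, A separably representable counterexample to Naimark's problem in ZFC, preprint (2026), arXiv:2609.26930.

[15] N. Weaver, A prime C\*-algebra that is not primitive, *J. Funct. Anal.* **203** (2003), 356–361; arXiv:math/0106252.
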